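\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jn}{\langle\nabla\rangle}
\newcommand{\pl}{\partial^{\leq1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sD}{\mathsf{D}}

\begin{document}

\title[Klein-Gordon scattering below the mass-critical exponent]{Large data Klein-Gordon scattering below the mass-critical exponent in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
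We study the defocusing Klein-Gordon equation on $\R\times\R^3$ with power $19/10<p<7/3$. This range lies below the mass-critical exponent and contains the quadratic power. We prove that every radial solution whose energy has a finite first moment scatters in the energy space, with no smallness assumption. The proof combines the improved dispersion of spherically symmetric waves with an almost conservation law, obtained by comparing the solution with itself one period later.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the defocusing Klein-Gordon equation
\begin{equation}\label{kg}
(\partial_t^2-\Delta+1)u+|u|^{p-1}u=0,\qquad u:\R\times\R^3\to\R.
\end{equation}
For $1<p\leq5$ its finite energy solutions are global and conserve
\[E=\int_{\R^3}\frac{u_t^2+|\nabla u|^2+u^2}{2}+\frac{|u|^{p+1}}{p+1}\,dx.\]
The classical problem of asymptotic completeness asks whether solutions of arbitrary size approach free solutions as $t\to\pm\infty$. For localized data this is expected when $p>5/3$. It fails in general when $p\leq5/3$ (Glassey \cite{Gl}, Matsumura \cite{Ma}).

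Small solutions are well understood. Strauss \cite{St} treated $p>2$, Klainerman \cite{Kl} and Shatah \cite{Sh} treated smooth quadratic nonlinearities, and Lindblad-Sogge \cite{LS} reached $p>5/3$. Guo-Shen \cite{GS} proved scattering for small radial data in the energy space in the quadratic case. Deng \cite{De} handled quadratic systems with arbitrary speeds and masses by exploiting the asymptotic spherical symmetry of Klein-Gordon waves.

For large solutions, scattering was proved by Morawetz-Strauss \cite{MS} for $p=3$, by Brenner \cite{Br} and Ginibre-Velo \cite{GV} for $7/3<p<5$, and by Nakanishi \cite{Na2} for $p=5$. The mass-critical power $p=7/3$ was settled by Cheng-Guo-Masaki \cite{CGM}, following the two dimensional work of Killip-Stovall-Visan \cite{KSV}. Below $7/3$ the Strichartz theory on which the energy space results rest breaks down at low frequencies. For the Schr\"odinger equation one gets past the mass-critical power by means of the pseudoconformal law (Ginibre-Velo \cite{GV0}, Tsutsumi-Yajima \cite{TY}), but \eqref{kg} has no such law. We know of no scattering theorem for general large solutions of \eqref{kg} with $p<7/3$, even for smooth, compactly supported, radial data.

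Our result gives such a theorem in the radial class.

\begin{theorem}\label{main}
Let $19/10<p<7/3$, and let $u$ be the solution of \eqref{kg} with data $(u_0,u_1)$. Assume that:
\begin{enumerate}
\item $u_0$ and $u_1$ are radial;
\item $\displaystyle B:=\int_{\R^3}(1+|x|)\big(u_1^2+|\nabla u_0|^2+u_0^2\big)\,dx<\infty$.
\end{enumerate}
Then the following hold.
\begin{enumerate}
\item There are solutions $u^{\pm}$ of $(\partial_t^2-\Delta+1)u^\pm=0$ such that
\begin{equation}\label{scat}
\lim_{t\to\pm\infty}\big(\|u(t)-u^\pm(t)\|_{H^1}+\|\partial_tu(t)-\partial_tu^\pm(t)\|_{L^2}\big)=0.
\end{equation}
\item For every $\epsilon>0$ and $T\geq1$,
\begin{equation}\label{pot}
\int_{-T}^{T}\int_{\R^3}|u|^{p+1}\,dx\,dt\leq C(p,\epsilon,B)\,T^{\epsilon}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem shows that neither the mass-critical power $7/3$ nor the Strauss power $2$ is a threshold for asymptotic completeness of radial solutions. It does not cover non-radial data or the range $5/3<p\leq19/10$. The number $19/10$ comes from the condition $\kappa>0$ in \eqref{param}, and we do not claim that it is sharp.
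\end{remark}

\subsection{Notations and choice of parameters}
\subsubsection{Notations}
Put
\[\alpha=p-1,\qquad\gamma=\frac{3\alpha}{2}\in(1,2),\qquad F(a)=|a|^\alpha a,\qquad G(a)=\frac{|a|^{2+\alpha}}{2+\alpha}.\]
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\R^3)$. For a function $q(s,x)$ let $\pl q=(q,\partial_sq,\nabla q)$, and let $\sD=\nabla\jn^{-1}$.

Fix a smooth radial function $0\leq\varphi\leq1$ that equals $1$ for $|x|\leq1$ and $0$ for $|x|\geq2$. Let $P_{\leq\nu}$ be the multiplier with symbol $\varphi(\xi/\nu)$, and $P_{>\nu}=1-P_{\leq\nu}$. Radial functions satisfy the well-known bounds
\begin{equation}\label{radial}
|x|^{1/2}|f(x)|\lesssim\|\nabla f\|,\qquad|x||f(x)|\lesssim\|f\|^{1/2}\|\nabla f\|^{1/2}.
\end{equation}

\subsubsection{Choice of parameters}
We fix
\begin{equation}\label{param}
\beta=\min\Big(\alpha,\frac{11}{12}\Big),\qquad\sigma=\frac{5\beta-4}{4},\qquad\kappa=2\sigma-\frac14.
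\end{equation}
Since $\alpha>9/10$, we have $0<\kappa\leq1/24$, $\sigma<1/4$ and $2\sigma\leq\beta/2\leq\alpha/2$. Three more parameters are chosen in the order
\[\Lambda\gg1,\qquad\nu\ll_\Lambda1,\qquad H_0\ll_{\Lambda,\nu}1.\]
Implicit constants may depend on $p,B,\Lambda,\nu$. The constant in a term written $O_\Lambda(\cdot)$ does not depend on $\nu$.

\subsection{Description of the methods}
\subsubsection{Hyperboloids and the missing conservation law}
As in \cite{Kl}, we foliate the light cone by the hyperboloids $t^2-|x|^2=\rho^2$. The energy on a hyperboloid consists of the rest energy, a gradient part $K$ and a potential part $P$. It decreases at the rate $(2K+\gamma P)/\rho$. This gives $\int(K+P)\,d\rho/\rho<\infty$, a relative of the Morawetz estimate of \cite{Na1}, but no rate of decay.

For the Schr\"odinger equation the rest energy is replaced by the conserved mass. Subtracting it gives a closed differential inequality for $K+P$. For \eqref{kg} we need a substitute for the mass. If $K+P$ has average size $H$ on $[T,\Lambda T]$, the substitute must be conserved up to $o(H)$ on this whole interval. An error of size $H^{100}$ per unit time is not enough, because $T$ may be arbitrarily large compared with $1/H$.

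\subsubsection{Comparison across one period}
A slow Klein-Gordon wave $v$ is almost $2\pi$-periodic in time. In the spirit of the theory of adiabatic invariants \cite{Ar}, we compare $v(s)$ with $v^+(s)=v(s+2\pi)$. The symplectic product of these two states, corrected by the potential energy, measures $K+P$ at low frequencies.

The nonlinear error in its time derivative is exactly the error of the trapezoid rule for $\int_v^{v^+}F$. It is therefore of order $2+\beta$ in the small quantity $v^+-v$, and only H\"older continuity of $F'$ is needed to see this.

\subsubsection{Spherical symmetry and improved dispersion}
To integrate this error over arbitrarily long times we use the key idea of \cite{De}. A spherically symmetric Klein-Gordon wave disperses along each ray like a one dimensional wave, and this improves on the generic estimates; see also the radial Strichartz estimates of Guo-Wang \cite{GW}.

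Here the improvement holds for large nonlinear solutions. On average in time, the bound $|v|\lesssim|x|^{-1}$ from \eqref{radial} becomes $|x|^{-5/4}$. Thus $|v|^\alpha$ is a short range potential even when $\alpha\leq1$. Combined with local energy estimates in the style of \cite{Mo,KSS}, this gives a bilinear estimate whose constant does not depend on the length of the time interval. It controls the error above, and it shows that high frequencies evolve linearly.

\subsubsection{Plan of this paper}
Section \ref{norms} contains the linear and bilinear estimates. Section \ref{reduction} reduces Theorem \ref{main} to Proposition \ref{core}. The proof of that proposition is set up in Section \ref{setup}, and completed for high and low frequencies in Sections \ref{high} and \ref{low}. Two elementary lemmas are proved in Section \ref{aux}.

\section{Norms and basic estimates}\label{norms}
Let $J$ be a compact time interval with $|J|\geq2\pi$, and let
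\[\cL=\partial_s^2+\cA(s),\qquad\cA(s)=m(s)^2-c(s)^2\Delta.\]
We work in one of two settings:
\begin{itemize}
\item[(F)] $c=m=1$;
\item[(E)] $c=T/s$, $m^2=1+1/(4s^2)$ and $J\subset[T,2\Lambda T]$, where $T$ exceeds an absolute constant.
\end{itemize}
No constant in this section depends on $T$ or $J$. Solutions are understood to lie in $C(J;H^1)\cap C^1(J;L^2)$, with source in $L^2(J\times\R^3)$. In this class the multiplier identities below are justified by mollification.

The usual energy inequality holds in both time directions. By Lemma \ref{osc} and Duhamel's formula, on any interval $I\subset J$ of length $2\pi$ we also have
\begin{equation}\label{obs}
\sup_I\|\pl q\|\lesssim\|q\|_{L^2_IH^1}+\|\cL q\|_{L^1_IL^2}.
\end{equation}

\subsection{The definition of the norms}
The letter $R$ ranges over $1,2,4,\dots$. Let $A_1=\{|x|\leq1\}$ and $A_R=\{R/2<|x|\leq R\}$ for $R\geq2$. Let $\widetilde A_R$ be the union of $A_R$ and its neighbors. Let $\cI_R$ be the partition of $J$ by the points of $2\pi R\mathbb{Z}$.

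\begin{definition}
We set
\begin{gather*}
\|f\|_{LE}=\sup_RR^{-1/2}\|f\|_{L^2(J\times A_R)},\qquad\|f\|_{LE^*}=\sum_RR^{1/2}\|f\|_{L^2(J\times A_R)},\\
\|f\|_X=\sup_R\Big(\sum_{I\in\cI_R}\|f\|_{L^\infty_IL^2(A_R)}^2\Big)^{1/2}.
\end{gather*}
\end{definition}

Clearly $\|f\|_{LE}\lesssim\|f\|_X$ and $\iint|fq|\leq\|f\|_{LE^*}\|q\|_{LE}$.

A Fourier multiplier with symbol in $S^0_{1,0}$ maps $L^2(A_{R'})$ to $L^2(A_R)$ with norm $\lesssim\min(R/R',R'/R)^{10}$. Since the partitions $\cI_R$ are nested, such a multiplier is bounded on all three spaces. Similarly, translation by $x'\in\R^3$ has norm $\lesssim\langle x'\rangle^C$, and time translations by at most $2\pi$ are bounded.

\subsection{Linear and bilinear estimates}
\begin{proposition}[Improved dispersion]\label{disp}
Suppose that $v$ is radial, $\sup_J\|\pl v\|\lesssim1$ and $|\cL v|\leq|v|^{1+\alpha}$. Then
\begin{equation}\label{block}
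\|v\|_{L^4_IL^\infty(A_R)}\lesssim R^{-1}\qquad\text{for }R\geq2,\ I\in\cI_R.
\end{equation}
\end{proposition}

\begin{proof}
We first prove the one dimensional estimate
\begin{equation}\label{1d}
\|\psi\|_{L^4_IL^\infty(\R)}\lesssim\sup_I\|\pl\psi\|_{L^2(\R)}+\|\cL\psi\|_{L^1_IL^2(\R)}.
\end{equation}
Let $\omega(s)=(m^2-c^2\partial_r^2)^{1/2}$ and $a=\psi_s+i\omega\psi$. Then $a_s-i\omega a=\cL\psi+i\dot\omega\psi$. The last term vanishes in setting (F). In setting (E) its $L^2$ norm is $\lesssim T^{-1}\|\psi\|_{H^1}$, while $|I|\lesssim T$. So it suffices to bound $S(s)=\omega(s)^{-1}\exp(i\int^s\omega)$ from $L^2$ to $L^4L^\infty$.

On $\langle\xi\rangle\sim N$, the symbol of $S(s)S(s')^*$ has amplitude $O(N^{-2})$, and its phase has second derivative $\gtrsim|s-s'|N^{-3}$ in absolute value. Van der Corput's lemma and summation over dyadic $N$ give
\[\|S(s)S(s')^*\|_{L^1\to L^\infty}\lesssim|s-s'|^{-1/2}.\]
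The $TT^*$ argument and the Hardy-Littlewood-Sobolev inequality now give \eqref{1d}.

Let $M$ be the best constant in \eqref{block}. By \eqref{radial} it is finite, and the case $R=2$ is trivial. For $R\geq4$ apply \eqref{1d} to $\psi=r\chi v$, where $\chi$ is a radial cutoff at scale $R$, equal to $1$ on $A_R$ and supported in $\widetilde A_R$.

The commutator with $\chi$ is $O(R^{-1})$ in $L^2$, hence $O(1)$ in $L^1_IL^2$. On $\widetilde A_R$ we have $|v|^\alpha\lesssim|v|^\beta$, so the nonlinear term contributes at most a constant times
\[\big\||v|^\beta\big\|_{L^1_IL^\infty(\widetilde A_R)}\lesssim R^{1-\beta/4}(M/R)^\beta=R^{-\sigma}M^\beta.\]
Thus $M\lesssim1+M^\beta$. Since $\beta<1$, we get $M\lesssim1$.
\end{proof}

\begin{proposition}[Bilinear estimate]\label{bil}
Let $0<\mu\leq1$. Suppose that $|f|\leq b\mu\jx^{-1}$, and that $\|f\|_{L^4_IL^\infty(A_R)}\leq bR^{-1}$ for all $R$ and $I\in\cI_R$. Then
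\begin{gather}
R^{1/2}\big\||f|^\beta q\big\|_{L^2(J\times A_R)}\lesssim b^\beta\min(\mu^\beta R^{1-\beta},R^{-\sigma})\|q\|_X,\label{bil1}\\
\big\||f|^\beta q\big\|_{LE^*}\lesssim b^\beta\mu^{4\sigma}\|q\|_X.\label{bil2}
\end{gather}
\end{proposition}

\begin{proof}
On each $I\times A_R$ put $|f|^\beta$ in $L^2L^\infty$ and $q$ in $L^\infty L^2$. By H\"older's inequality in time, the two hypotheses give the two bounds in \eqref{bil1}. These bounds agree at $R=\mu^{-4}$, and summation in $R$ gives \eqref{bil2}.
\end{proof}

\begin{proposition}[Local energy]\label{le}
Write $e=\sup_J\|\pl q\|$.
\begin{enumerate}
\item Suppose $\cL q+kF(q)=f$, where $k(s,x)\geq0$ is bounded, Lipschitz, radial and nonincreasing in $|x|$. Then
\begin{equation}\label{mor}
\big\||\nabla q|+\jx^{-1}|q|\big\|_{LE}^2+\iint\frac{kG(q)}{\jx}\lesssim\sup_J\|q_s\|\|\nabla q\|+\|f\|_{LE^*}^2.
\end{equation}
\item If $\cL q=f$, then
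\begin{align}
\|\pl q\|_X&\lesssim e+\|(q,\nabla q)\|_{LE}+\|f\|_{LE^*},\label{le1}\\
\|\pl\sD q\|_X&\lesssim e+\|f\|_{LE^*}.\label{le2}
\end{align}
\item If $\cL q=f$, $\widehat q$ is supported in $|\xi|\geq\nu$, and $s_0=\min J$, then
\begin{equation}\label{le3}
e+\|\pl q\|_X\lesssim\|\pl q(s_0)\|+\|f\|_{LE^*}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $a=(R^2+|x|^2)^{1/2}$. The Morawetz multiplier $\mathcal{M}=\nabla a\cdot\nabla+\frac12\Delta a$ is antisymmetric, so
\begin{multline*}
\frac{d}{ds}\langle q_s,\mathcal{M}q\rangle+c^2\int\Big(\nabla^2a(\nabla q,\nabla q)-\frac14\Delta^2a\,q^2\Big)\\
+\int\Big(\frac\alpha2k\Delta a-\nabla a\cdot\nabla k\Big)G(q)=\langle f,\mathcal{M}q\rangle.
\end{multline*}
Here $\nabla^2a\geq R^2a^{-3}$, $-\Delta^2a=15R^4a^{-7}$ and $2/a\leq\Delta a\leq3/a$. Also $\|\mathcal{M}q\|\lesssim\|\nabla q\|$ by Hardy's inequality. Integrate in time, take the supremum over $R$, and absorb the $LE$ norm that appears on the right.

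(2) If $2\pi R>|J|$, then $\cI_R$ has at most two elements and we use the bound by $e$. Otherwise, enlarge $I\in\cI_R$ to an interval $I'\subset J$ of length $2\pi R$, and take a cutoff $\chi$ as in the proof of Proposition \ref{disp}. Apply \eqref{obs} to $\chi q$ on the best of the $R$ periods in $I'$, and then the energy inequality. This gives
\[\|\pl q\|_{L^\infty_IL^2(A_R)}\lesssim R^{-1/2}\|(q,\nabla q)\|_{L^2(I'\times\widetilde A_R)}+R^{1/2}\|f\|_{L^2(I'\times\widetilde A_R)}.\]
Square summation in $I$ proves \eqref{le1}. For \eqref{le2}, apply \eqref{le1} to $\sD q$. We have $\|(\sD q,\nabla\sD q)\|_{LE}\lesssim\|\nabla q\|_{LE}$, which is controlled by \eqref{mor} with $k=0$.

(3) Now $q$ is obtained from $\sD q$ by a multiplier of order zero, so $\|\pl q\|_X\lesssim e+\|f\|_{LE^*}$. The energy identity gives $e^2\lesssim\|\pl q(s_0)\|^2+\|f\|_{LE^*}\|q_s\|_X$. Combining the two proves \eqref{le3}.
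\end{proof}

\section{Proof of Theorem \ref{main}: Reduction to a decay estimate}\label{reduction}
By time reversal it suffices to consider $t\to+\infty$. We place the data at $t=1$, and write $r=|x|$ and $U=ru$.

\subsection{Control of energy}
For $\rho\geq1$ and $y\in\R^3$ let
\[t=\rho\cosh|y|,\qquad r=\rho\sinh|y|,\qquad V(\rho,y)=\rho^{1/2}|y|^{-1}U(t,r).\]
Since $U_{tt}-U_{rr}+U+r^{-\alpha}F(U)=0$, the radial function $V$ solves
\begin{equation}\label{hyp}
V_{\rho\rho}-\rho^{-2}\Delta V+m^2V+\rho^{-\gamma}gF(V)=0,
\end{equation}
where $m^2=1+1/(4\rho^2)$ and $g(y)=(|y|/\sinh|y|)^\alpha$. Define
\[K=\frac{\|\nabla V\|^2}{2\rho^2},\qquad P=\rho^{-\gamma}\int gG(V)\,dy,\qquad\cE=\frac{\|V_\rho\|^2+m^2\|V\|^2}{2}+K+P.\]
Lemma \ref{init} shows that $V$ is a finite energy solution of \eqref{hyp} with $\cE(1)\lesssim1$. The energy identity gives $\cE'\leq-(2K+\gamma P)/\rho$. Hence
\begin{equation}\label{soft}
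\sup_{\rho\geq1}\cE(\rho)+\int_1^\infty(K+P)\frac{d\rho}{\rho}\lesssim1.
\end{equation}
We will estimate the integral of $K+P$ over one period,
\[h(\rho)=\int_\rho^{\rho+2\pi}(K+P)\,ds.\]

\begin{proposition}\label{core}
There is an absolute constant $C_*\geq1$ with the following property. For each $\Lambda\geq4$ there is $H_0=H_0(p,B,\Lambda)>0$ such that, if
\[T\leq T'\leq\Lambda T,\qquad T^{-1}\leq H\leq H_0,\qquad h\leq H\text{ on }[T,T'],\]
then
\[h(s)\leq C_*\frac Ts\,h(T)+\frac H\Lambda\qquad\text{for all }s\in[T,T'].\]
\end{proposition}

We assume this proposition for the rest of the section. Given $0<\epsilon<1$, choose $\Lambda$ with $5C_*\leq\Lambda^\epsilon$, and put $\widetilde h(\rho)=\max(h(\rho),1/\rho)$. By \eqref{soft} there is $T\lesssim1$ such that $H:=4C_*\widetilde h(T)\leq H_0$.

For any such $T$, the proposition improves the bound $h\leq H$ on $[T,T']$ to $h\leq H/2$. By continuity it applies with $T'=\Lambda T$, and so
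\[\widetilde h(\Lambda T)\leq5C_*\Lambda^{-1}\widetilde h(T)\leq\Lambda^{-1+\epsilon}\widetilde h(T).\]
Iteration gives
\begin{equation}\label{decay}
h(\rho)\lesssim_\epsilon\rho^{-1+\epsilon}.
\end{equation}
Since $dr\,dt=\rho\,d\rho\,d|y|$, the integral of $G(u)$ over the region $1\leq\rho\leq T$ equals $\int_1^TP\,d\rho$. The rest of $\{1\leq t\leq T\}$ is covered by \eqref{ext}. This proves \eqref{pot}.

\subsection{No energy remains at zero velocity}
\begin{proposition}\label{zero}
We have
\[\lim_{\eta\to0}\limsup_{T\to\infty}\frac1T\int_T^{2T}\int_{|x|\leq\eta t}u_t^2\,dx\,dt=0.\]
\end{proposition}

\begin{proof}
Use \eqref{decay} with $\epsilon=(2-\gamma)/10$. For small $\eta$ define $\rho_0$ by $\eta=\rho_0^{-1/2+\epsilon}$. Let $\cE_\eta(\rho)$ be the integral of the density of $\cE$ against $\varphi(y/\eta)$. The local energy identity gives $\cE_\eta'\lesssim\eta^{-1}\rho^{-1}K^{1/2}$. So for $\rho\geq\rho_1\geq\rho_0$,
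\begin{equation}\label{flux}
\cE_\eta(\rho)\leq\cE_\eta(\rho_1)+C\eta^{-1}\rho_0^{(-1+\epsilon)/2}=\cE_\eta(\rho_1)+C\rho_0^{-\epsilon/2}.
\end{equation}

By H\"older's inequality,
\[\int_{|y|\leq2\eta}V^2\,dy\lesssim\big((\eta\rho)^\gamma P\big)^{2/(2+\alpha)}.\]
The average of the right side over $[\rho_0,2\rho_0]$ tends to zero as $\eta\to0$, because $\gamma/2-1+(\gamma+1)\epsilon<0$. The same is true of the average of $K+P$.

Now multiply \eqref{hyp} by $\theta(\rho/\rho_0)\varphi(y/\eta)V$, where $0\leq\theta\in C_c^\infty(1,2)$ has integral one. This bounds the corresponding average of $V_\rho^2$ by the two averages above, plus $O((\eta\rho_0)^{-1})$. Hence there is $\rho_1\in[\rho_0,2\rho_0]$ with $\cE_\eta(\rho_1)=o(1)$ as $\eta\to0$. By \eqref{flux},
\[\lim_{\eta\to0}\limsup_{\rho\to\infty}\cE_\eta(\rho)=0.\]

Finally, $|x|\leq\eta t$ implies $|y|\leq2\eta$ for small $\eta$. A change of variables therefore gives
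\[\int_T^{2T}\int_{|x|\leq\eta t}u_t^2\,dx\,dt\lesssim\int_{T/2}^{2T}\big(\cE_{2\eta}+K+\rho^{-2}\big)\,d\rho,\]
and the claim follows.
\end{proof}

\subsection{Scattering}
Let $f(t)=e^{-it\jn}(u_t+i\jn u)$. Then $f_t=-e^{-it\jn}F(u)$ and $\|f\|^2\leq2E$. Statement \eqref{scat} says that $f(t)$ converges in $L^2$. As in \cite{Ta,LiS}, we first split off a free wave and then study what remains. In this subsection $\nu>0$ is arbitrary.

\emph{Step 1: frequencies away from zero.} We use setting (F). By \eqref{mor}, $\|\nabla u\|_{LE}\lesssim1$ on $[1,\infty)$. For $\|f_0\|=1$ let
\[\Theta=e^{it\jn}\nabla\Delta^{-1}P_{>\nu}f_0.\]
This is a free solution, so $\|\pl\Theta\|_X\lesssim1$ by \eqref{le3}. An integration by parts in $x$ gives
\begin{align*}
|\langle P_{>\nu}(f(t_2)-f(t_1)),f_0\rangle|&\lesssim\int_{t_1}^{t_2}\int|u|^\alpha|\nabla u||\Theta|\,dx\,dt\\
&\lesssim\sum_RR^{-\sigma}R^{-1/2}\|\nabla u\|_{L^2([t_1,\infty)\times A_R)}.
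\end{align*}
For $R\geq2$ we used \eqref{radial}, \eqref{block} and \eqref{bil1}. For $R=1$ we used $|u|^\alpha\lesssim|x|^{-1}$ and Hardy's inequality.

The last sum tends to zero as $t_1\to\infty$, by dominated convergence. Hence $f(t)$ has a weak limit $f_+$, and $P_{>\nu}f(t)\to P_{>\nu}f_+$ strongly for every $\nu$. Let $u^+$ be the free solution with profile $f_+$.

\emph{Step 2: low frequencies.} Let $\vartheta=\min(r/t,1)$. Where $\rho\geq1$ we have $U_r+\vartheta U_t=t^{-1}\partial_{|y|}U$. Elsewhere $1-\vartheta\leq1/t$. So \eqref{soft} and \eqref{ext} imply
\begin{equation}\label{ray}
\int_1^\infty\int_0^\infty|U_r+\vartheta U_t|^2\,dr\,\frac{dt}{t}<\infty.
\end{equation}
For small $\eta$ let $\chi=\varphi(2x/(\eta t))$ and $a=(1-\chi)/\vartheta$. Then $|a|\lesssim\eta^{-1}$, and
\[u_t=\chi u_t+\frac ar(U_r+\vartheta U_t)-\operatorname{div}\Big(\frac{ax}{r}u\Big)+O\big(\eta^{-2}t^{-1}|u|\big).\]
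After applying $P_{\leq\nu}$, the divergence term has norm at most $C\nu/\eta$, with $C$ independent of $\nu$ and $\eta$. We let $T\to\infty$, then $\nu\to0$, then $\eta\to0$. By \eqref{ray} and Proposition \ref{zero},
\[\lim_{\nu\to0}\limsup_{T\to\infty}\frac1T\int_T^{2T}\|P_{\leq\nu}u_t\|^2\,dt=0.\]
Together with Step 1, this shows that $T^{-1}\int_T^{2T}\|u_t-u_t^+\|^2\,dt\to0$.

\emph{Step 3: equipartition of energy.} We have
\[\frac d{dt}\langle u,u_t\rangle=2\|u_t\|^2-2E-\alpha\int G(u)\,dx.\]
Thus the averages of $\|u_t\|^2$ over $[T,2T]$ are at least $E-o(1)$. The same identity for the free equation shows that the averages of $\|u_t^+\|^2$ tend to $\frac12\|f_+\|^2$.

By Step 2, $\|f_+\|^2\geq2E\geq\|f(t)\|^2$. The weak convergence $f(t)\rightharpoonup f_+$ is therefore strong. This proves \eqref{scat}.

\section{Proof of Proposition \ref{core}: The setup}\label{setup}
Let $J=[T,T'+2\pi]$ and $v(s,x)=T^{-3/2}V(s,x/T)$. In setting (E), equation \eqref{hyp} becomes
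\begin{equation}\label{v}
\cL v+kF(v)=0,\qquad k(s,x)=c(s)^\gamma g(x/T).
\end{equation}
Here $0<k\leq1$, $|\nabla k|\lesssim T^{-1}$, and $k$ decreases in $|x|$. Moreover
\[K=\frac{c^2}{2}\|\nabla v\|^2,\qquad P=\int kG(v)\,dx,\qquad\sup_J\|\pl v\|\lesssim1.\]
In particular \eqref{block} holds for $v$.

By a \emph{period} we mean an interval $[s,s+2\pi]$ with $s\in[T,T']$. For such $s$ we write $q^+(s)=q(s+2\pi)$. Define
\[w=v^+-v,\qquad\zeta=(1-\jn^{-2})v=-\sD\cdot\sD v,\]
and extend $w$ by zero for $s>T'$. Applying Duhamel's formula for $\partial_s^2+1$ to $\jn^{-2}v$ gives $w=w_1+w_2$, where
\begin{equation}\label{w}
\begin{aligned}
w_1(s)&=\zeta^+(s)-\zeta(s)+\int_s^{s+2\pi}\sin(s'-s)\big[c^2\zeta+(m^2-1)\jn^{-2}v\big](s')\,ds',\\
w_2(s)&=\int_s^{s+2\pi}\sin(s'-s)\,\jn^{-2}\big[kF(v)\big](s')\,ds'.
\end{aligned}
\end{equation}
No constant in this section depends on $\nu$. We use $T^{-1}\leq H\ll1$ freely.

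\subsection{Bounds for $v$ and $w$}
\begin{proposition}
For every period $I$,
\begin{equation}\label{fixed}
\sup_J\big(\|\nabla v\|+\|\pl\sD v\|+\|w\|_{H^1}\big)\lesssim H^{1/2},\qquad\|kF(v)\|_{L^2_IL^2}\lesssim H^{3/4}.
\end{equation}
In addition,
\begin{gather}
\|\nabla v\|_{LE}\lesssim H^{1/4},\qquad\|F(v)\|_{L^2(J\times A_1)}\lesssim H^{\alpha/2+1/4},\label{loc}\\
\|\jx^{-\beta/2}kF(v)\|_{L^2(J\times\R^3)}^2\lesssim H^{1/2+\beta/4}.\label{wF}
\end{gather}
\end{proposition}

\begin{proof}
Let $\tau=\alpha/(4-\alpha)$, so that $\tau>1/4$. The H\"older and Sobolev inequalities give
\[\|kF(v)\|^2\lesssim P^{1-\tau}K^{3\tau}\leq(K+P)K^{2\tau}.\]
Since $K\lesssim1$, we get $\|kF(v)\|_{L^2_IL^2}^2\lesssim H$. Now \eqref{obs}, applied to $\sD v$, bounds $\|\pl\sD v\|$ and $\|\nabla v\|$ by $H^{1/2}$. Thus $K\lesssim H$, and the displayed inequality improves the bound on $kF(v)$ to $H^{3/4}$. The bound on $w$ follows from \eqref{w}.

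By \eqref{radial} we now have
\begin{equation}\label{point}
|v|\lesssim\min\big(H^{1/2}|x|^{-1/2},\,H^{1/4}|x|^{-1}\big).
\end{equation}
When \eqref{mor} is applied to \eqref{v}, its right side is $\lesssim H^{1/2}$. This gives the first bound in \eqref{loc}. It also gives the second, because
\[\|F(v)\|_{L^2(A_1)}\lesssim\|\nabla v\|^\alpha\|v\|_{H^1(A_1)}.\]

The second bound in \eqref{loc} covers the part $|x|\leq1$ of \eqref{wF}. For $|x|>1$ we have $\jx^{-\beta}|v|^\alpha\lesssim H^{\beta/4}\jx^{-1}$, and we use the potential term in \eqref{mor}.
\end{proof}

\subsection{Truncation of the nonlinearity}
By \eqref{point} we can choose $\lambda\sim H^{1/2}$ such that $|v|\leq\lambda$ for $|x|\geq1$. Write $[a]=\min(|a|,\lambda)$ and
\[F=F_1+F_2,\qquad F_1(a)=\varphi(a/\lambda)F(a).\]
Since $\beta\leq\min(\alpha,1)$ and $\lambda\leq1$, scaling gives
\begin{equation}\label{holder}
|F_1'(a)|\lesssim[a]^\beta,\qquad|F_1'(a)-F_1'(b)|\lesssim[a-b]^\beta.
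\end{equation}
The function $F_2(v)$ is supported in $A_1$. So by \eqref{loc},
\begin{equation}\label{F2}
\|F_2(v)\|_{LE^*}\lesssim H^{2\sigma+1/4}.
\end{equation}

Let $\delta_{x'}v(x)=v(x)-v(x-x')$. We claim that
\begin{equation}\label{three}
\begin{aligned}
\|[v]^\beta q\|_{LE^*}&\lesssim H^\sigma\|q\|_X,\\
\|[w]^\beta q\|_{LE^*}&\lesssim H^{2\sigma}\|q\|_X,\\
\|[\delta_{x'}v]^\beta q\|_{LE^*}&\lesssim\langle x'\rangle^2H^{2\sigma}\|q\|_X.
\end{aligned}
\end{equation}
Each bound follows from \eqref{bil2}. For $[v]$ take $\mu=H^{1/4}$, using \eqref{point} and \eqref{block}. For $[w]$ take $\mu=H^{1/2}$, using \eqref{radial}, \eqref{fixed} and \eqref{block}. In both cases the bound $[\,\cdot\,]\leq\lambda$ handles $R=1$.

For $[\delta_{x'}v]$ take $\mu=H^{1/2}$ and $b\sim\langle x'\rangle^2$. If $R\geq8\langle x'\rangle$, radial symmetry and Cauchy-Schwarz give $|\delta_{x'}v|\lesssim|x'|^{1/2}R^{-1}\|\nabla v\|$ on $A_R$, and \eqref{block} applies to both terms of the difference. For smaller $R$ we use $[\delta_{x'}v]\leq\lambda$.

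Finally, each $\cI_R$ has $O(T)$ elements. Hence $\|v\|_X\lesssim T^{1/2}$, and
\begin{equation}\label{slow}
T^{-1}\|F_1(v)\|_{LE^*}\lesssim H^\sigma T^{-1/2}\leq H^{\sigma+1/2}.
\end{equation}

\subsection{Bounds in $X$}
\begin{proposition}
We have
\begin{equation}\label{X}
\|\nabla v\|_X\lesssim H^{1/4},\qquad\|\pl\zeta\|_X+\|(w_1,\nabla w_1)\|_X\lesssim H^{\sigma+1/4}.
\end{equation}
\end{proposition}

\begin{proof}
The function $q=\sD v$ solves $\cL q=f$, where
\[f=-\sD(kF_2(v))-\jn^{-1}\nabla(kF_1(v)).\]
By \eqref{holder}--\eqref{slow},
\[\|f\|_{LE^*}\lesssim H^{2\sigma+1/4}+H^\sigma\|\nabla v\|_X.\]
On the other hand, \eqref{le1}, \eqref{fixed} and \eqref{loc} give
\[\|\nabla v\|_X\lesssim\|(q,\nabla q)\|_X\lesssim H^{1/4}+\|f\|_{LE^*}.\]
These norms are finite because $J$ is compact. For small $H_0$ we can absorb the term $H^\sigma\|\nabla v\|_X$. This gives $\|\nabla v\|_X\lesssim H^{1/4}$ and $\|f\|_{LE^*}\lesssim H^{\sigma+1/4}$.

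Now \eqref{le2} for $q$ gives the bound on $\zeta$. The bound on $w_1$ follows from \eqref{w}, in which the term containing $m^2-1$ contributes $O(T^{-3/2})$.
\end{proof}

\section{High frequencies}\label{high}
Let $z=P_{>\nu}v$, so that $\cL z=f:=-P_{>\nu}(kF(v))$. Put
\[h_{\mathrm{hi}}(s)=\int_s^{s+2\pi}\frac{c^2}{2}\|\nabla z\|^2\,ds'.\]

\begin{proposition}\label{hiprop}
We have
\begin{equation}\label{z}
\|f\|_{LE^*}\lesssim H^{1/2+\kappa},\qquad\|z\|_{LE}\lesssim H^{1/2}.
\end{equation}
Moreover, there is an absolute constant $C_*\geq1$ such that
\begin{equation}\label{hi}
h_{\mathrm{hi}}(s)\leq C_*\frac Ts\,h_{\mathrm{hi}}(T)+O(H^{1+\kappa})\qquad\text{for }s\in[T,T'].
\end{equation}
\end{proposition}

\begin{proof}
Recall that $2\sigma+1/4=1/2+\kappa$. The contribution of $F_2$ to $f$ is therefore bounded by \eqref{F2}.

For $F_1$ we use a simple form of Bony's paralinearization \cite{Bo}. Let $\Phi$ be the Schwartz kernel of $P_{\leq\nu}$. It has integral one, so $P_{>\nu}q=\int\Phi(x')\delta_{x'}q\,dx'$. By Taylor's formula and \eqref{holder},
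\begin{multline*}
\big|P_{>\nu}(kF_1(v))-kF_1'(v)z\big|(x)\\
\lesssim\int|\Phi(x')|\Big([\delta_{x'}v(x)]^\beta|\delta_{x'}v(x)|+\frac{|x'|}{T}\big|F_1(v(x-x'))\big|\Big)\,dx'.
\end{multline*}
The function $z$ is obtained from $\zeta$ by a multiplier of order zero. So \eqref{X} gives
\[\|z\|_X\lesssim H^{\sigma+1/4},\qquad\|\delta_{x'}v\|_X\lesssim\langle x'\rangle^CH^{1/4}.\]
With \eqref{three} and \eqref{slow}, we obtain
\[\|f\|_{LE^*}\lesssim H^\sigma H^{\sigma+1/4}+H^{2\sigma}H^{1/4}+H^{\sigma+1/2}\lesssim H^{1/2+\kappa}.\]
Since $\|\pl z(T)\|\lesssim H^{1/2}$ by \eqref{fixed}, the second bound in \eqref{z} follows from \eqref{le3}.

Let $z_0$ solve $\cL z_0=0$ with the same data as $z$ at time $T$. By \eqref{le3},
\[\sup_J\|\pl(z-z_0)\|\lesssim H^{1/2+\kappa}.\]
So it suffices to prove \eqref{hi} for $z_0$, without the error term. Apply Lemma \ref{osc} to $\widehat{z_0}(\cdot,\xi)$, with $\omega(s)^2=m^2+c^2|\xi|^2$. With absolute constants,
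\[\int_s^{s+2\pi}c^2|\xi|^2|\widehat{z_0}|^2\,ds'\sim\frac{c(s)^2|\xi|^2}{\omega(s)}\,\mathcal{N}(T,\xi),\]
where $\mathcal{N}$ is the action defined in that lemma. Since $s\omega(s)$ is increasing, $c(s)^2/\omega(s)\leq(T/s)/\omega(T)$. Integration in $\xi$ finishes the proof.
\end{proof}

\section{Low frequencies}\label{low}
Let $\mathsf{B}$ be the multiplier with symbol $\big(1-(1-\varphi(\xi/\nu))^2\big)^{1/2}$. This symbol is bounded by $1$ and supported in $|\xi|\leq2\nu$, and $\mathsf{B}^2+P_{>\nu}^2=1$. Put
\[K_{\mathrm{lo}}=\frac{c^2}{2}\|\nabla\mathsf{B}v\|^2,\qquad h_{\mathrm{lo}}(s)=\int_s^{s+2\pi}(K_{\mathrm{lo}}+P)\,ds'.\]
Then $h=h_{\mathrm{lo}}+h_{\mathrm{hi}}$. For $s\in[T,T']$ define
\begin{equation}\label{H}
\Omega[q]=\langle q_s,q^+\rangle-\langle q,q_s^+\rangle,\qquad\cH(s)=\frac12\Omega[\mathsf{B}v]-\frac\alpha2\int_s^{s+2\pi}P\,ds'.
\end{equation}
Note that $\Omega[\mathsf{B}v]=\Omega[v]-\Omega[z]$. In this section $\mathrm{Err}$ denotes any quantity of the form $O_\Lambda(\nu H)+O(H^{1+\kappa})$.

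\subsection{The size of the functional}
\begin{lemma}\label{size}
We have $\cH=h_{\mathrm{lo}}+\mathrm{Err}$ on $[T,T']$.
\end{lemma}

\begin{proof}
Fix $s$, and let $v_0(s')=\cos(s'-s)v(s)+\sin(s'-s)v_s(s)$. Set
\[Q=-(\partial_s^2+1)v=-c^2\Delta v+(m^2-1)v+kF(v).\]
The function $\langle\mathsf{B}\partial_{s'}v_0,\mathsf{B}v\rangle-\langle\mathsf{B}v_0,\mathsf{B}\partial_{s'}v\rangle$ vanishes at $s'=s$, and it equals $\Omega[\mathsf{B}v](s)$ at $s'=s+2\pi$. Differentiating it in $s'$, we find
\[\Omega[\mathsf{B}v](s)=\int_s^{s+2\pi}\langle\mathsf{B}^2v_0,Q\rangle\,ds'.\]
By Duhamel's formula and \eqref{fixed}, on this period we have
\[\|\mathsf{B}(v_0-v)\|=O_\Lambda(H^{1/2}),\qquad\|\mathsf{B}^2v_0-v\|\lesssim H^{1/2}.\]

The first bound gives $\|\nabla\mathsf{B}(v_0-v)\|=O_\Lambda(\nu H^{1/2})$. So the term $-c^2\Delta v$ in $Q$ contributes $\int2K_{\mathrm{lo}}+O_\Lambda(\nu H)$. By the second bound and \eqref{fixed}, the term $kF(v)$ contributes $\int(2+\alpha)P+O(H^{5/4})$. The remaining term contributes $O(T^{-2})$. Substituting into \eqref{H} proves the lemma.
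\end{proof}

\subsection{The trapezoid error}
Define
\[\cD(a,b)=G(b)-G(a)-\frac{F(a)+F(b)}{2}(b-a).\]

\begin{lemma}\label{trap}
We have $\displaystyle\int_T^{T'}\int|\cD(v,v^+)|\,dx\,ds\lesssim H^{1+\kappa}$.
\end{lemma}

\begin{proof}
The quantity $\cD(a,b)$ is the integral over $[a,b]$ of $F$ minus its linear interpolant. Hence $|\cD(a,b)|$ is at most $|b-a|^2$ times the oscillation of $F'$ on $[a,b]$. By \eqref{holder} and \eqref{point},
\[|\cD(v,v^+)|\lesssim[w]^\beta w^2\quad\text{for }|x|>1,\qquad|\cD(v,v^+)|\lesssim H^{\alpha/2}|x|^{-2}w^2\quad\text{for }|x|\leq1.\]
The kernels of $\jn^{-2}$ and $\nabla\jn^{-2}$ are integrable and decay exponentially. So \eqref{w} and \eqref{wF} give
\[\|\jx^{-\beta/2}(w_2,\nabla w_2)\|_{L^2(J\times\R^3)}^2\lesssim H^{1/2+\beta/4}.\]

For $|x|>1$ we treat $w_1$ by \eqref{three} and \eqref{X}, and $w_2$ by the bound $[w]\lesssim H^{1/2}\jx^{-1}$. This yields
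\[\iint[w]^\beta w^2\lesssim H^{2\sigma}\|w_1\|_X^2+H^{\beta/2}H^{1/2+\beta/4}\lesssim H^{1+2\kappa}+H^{1/2+3\beta/4}.\]
Both exponents exceed $1+\kappa$.

For $|x|\leq1$, Hardy's inequality bounds the integral by $H^{\alpha/2}\|w\|_{L^2_JH^1(A_1)}^2$. Since $\alpha/2\geq\beta/2\geq2\sigma$, this satisfies the same estimate.
\end{proof}

\subsection{The almost conservation law}
\begin{lemma}\label{law}
On $[T,T']$ we have
\[\cH'=-\frac{2\pi}{s}(2K_{\mathrm{lo}}+\gamma P)+\mathcal{R},\qquad\int_T^{T'}|\mathcal{R}|\,ds=\mathrm{Err}.\]
\end{lemma}

\begin{proof}
For any $q$,
\[\Omega[q]'=\langle(\cA^+-\cA)q,q^+\rangle+\langle\cL q,q^+\rangle-\langle q,(\cL q)^+\rangle.\]
Apply this to $v$ and to $z$. Since $aF(a)=(2+\alpha)G(a)$, we have
\[\cD(a,b)=\frac{aF(b)-bF(a)}{2}-\frac\alpha2\big(G(b)-G(a)\big).\]
We obtain the exact identity
\begin{multline*}
\cH'=\frac12\big\langle(\cA^+-\cA)\mathsf{B}v,\mathsf{B}v^+\big\rangle+\int(k^+-k)\Big(G(v)+\frac12F(v)w\Big)\,dx\\
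+\int k^+\cD(v,v^+)\,dx-\frac12\big(\langle f,z^+\rangle-\langle z,f^+\rangle\big),
\end{multline*}
where $f=\cL z$. By Lemma \ref{trap} and \eqref{z}, the second line is $O(H^{1+\kappa})$ in $L^1_s$.

For the first line, note that
\begin{gather*}
(c^+)^2-c^2=\Big(-\frac{4\pi}{s}+O(T^{-2})\Big)c^2,\qquad(m^+)^2-m^2=O(T^{-3}),\\
k^+-k=\Big(-\frac{2\pi\gamma}{s}+O(T^{-2})\Big)k.
\end{gather*}
Also $\|\nabla\mathsf{B}w\|=O_\Lambda(\nu H^{1/2})$ by \eqref{fixed}. So the first line equals $-2\pi s^{-1}(2K_{\mathrm{lo}}+\gamma P)$ plus
\[O_\Lambda(T^{-1}\nu H)+O\big(T^{-2}(K+P)+T^{-3}+T^{-1}H^{1/2}\|kF(v)\|\big).\]
The interval $J$ is covered by $O_\Lambda(T)$ periods. By \eqref{fixed} and the assumption $h\leq H$, these errors integrate to $O_\Lambda(\nu H)+O(H^{5/4})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Integrate $(s\cH)'$ from $T$ to $s$, and use Lemmas \ref{size} and \ref{law}. This gives
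\[sh_{\mathrm{lo}}(s)\leq Th_{\mathrm{lo}}(T)+\int_T^s\big(h_{\mathrm{lo}}-2\pi(2K_{\mathrm{lo}}+\gamma P)\big)\,ds'+T\cdot\mathrm{Err}.\]
By Fubini's theorem,
\[\int_T^sh_{\mathrm{lo}}\,ds'\leq2\pi\int_T^s(K_{\mathrm{lo}}+P)\,ds'+2\pi H.\]
Since $\gamma>1$ and $H/T\leq H^2$, we conclude that $h_{\mathrm{lo}}(s)\leq(T/s)h_{\mathrm{lo}}(T)+\mathrm{Err}$. Adding \eqref{hi}, we get
\[h(s)\leq C_*\frac Ts\,h(T)+O_\Lambda(\nu H)+O(H^{1+\kappa}).\]
Choose first $\nu$, and then $H_0$, so that each error term is at most $H/(2\Lambda)$. This proves Proposition \ref{core}, and with it Theorem \ref{main}.
\end{proof}

\section{Auxiliary results}\label{aux}
\subsection{A slowly varying oscillator}
\begin{lemma}\label{osc}
Let $b\geq0$, and let $\omega(s)=(1+b^2/s^2)^{1/2}$, or let $\omega\geq1$ be constant. Suppose $\ddot a+\omega^2a=0$, and define the action $\mathcal{N}=\omega^{-1}(|\dot a|^2+\omega^2|a|^2)$. If $T$ exceeds an absolute constant, then for $s\geq T$ we have, with absolute constants,
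\[\mathcal{N}(s)\sim\mathcal{N}(T),\qquad\int_s^{s+2\pi}\omega^2|a|^2\,ds'\sim\omega(s)\mathcal{N}(s).\]
\end{lemma}

\begin{proof}
We may assume that $a$ is real. Then $(a\dot a)'=\dot a^2-\omega^2a^2$ and $|a\dot a|\leq\mathcal{N}/2$. Also $|\dot\omega|\lesssim\omega/s$ and $|\ddot\omega|\lesssim\omega/s^2$. A direct computation gives
\[\Big(\mathcal{N}+\frac{\dot\omega}{\omega^2}a\dot a\Big)'=\Big(\frac{\dot\omega}{\omega^2}\Big)'a\dot a=O(s^{-2})\mathcal{N}.\]
Thus $\mathcal{N}(s)=(1+O(T^{-1}))\mathcal{N}(T)$. Next,
\[2\int_s^{s+2\pi}\omega^2a^2\,ds'=\int_s^{s+2\pi}\omega\mathcal{N}\,ds'-\big[a\dot a\big]_s^{s+2\pi}.\]
The boundary term is at most $\max\omega\mathcal{N}$ in absolute value. Since $2\pi>1$, the second claim follows.
\end{proof}

\subsection{The initial hyperboloid}
\begin{lemma}\label{init}
Let $u$ be as in Theorem \ref{main}, with data at $t=1$. Let $\mathcal{O}=\{t\geq1,\ t^2-r^2\leq1\}$. Then
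\begin{equation}\label{ext}
\iint_{\mathcal{O}}\big((U_t+U_r)^2+U^2+r^{-\alpha}G(U)\big)\,dr\,dt\lesssim1.
\end{equation}
Moreover, $V\in C([1,\infty);H^1)\cap C^1([1,\infty);L^2)$ and $\cE(1)\lesssim1$.
\end{lemma}

\begin{proof}
Assume first that the data are smooth and compactly supported. Let
\[\partial_\pm=\partial_t\pm\partial_r,\qquad W=\frac{U^2}{2}+r^{-\alpha}G(U),\qquad\mathfrak{e}=\frac{U_t^2+U_r^2}{2}+W.\]
By \eqref{radial} and Hardy's inequality, $\int(1+r)\mathfrak{e}(1,r)\,dr\lesssim1$.

The energy flux through the ray $r=t+a$, where $a\geq-1$, satisfies
\[\int_1^\infty\Big(\frac12(\partial_+U)^2+W\Big)(t,t+a)\,dt\leq\int_{1+a}^\infty\mathfrak{e}(1,r)\,dr.\]
Since $\mathcal{O}\subset\{r\geq t-1\}$, integration in $a$ gives \eqref{ext}.

Next, the equation for $U$ implies
\[\partial_-\Big(\frac{t+r}{2}(\partial_+U)^2\Big)+\partial_+\big((t+r)W\big)=2W-\alpha(t+r)r^{-\alpha-1}G(U)\leq2W.\]
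Integrate this inequality and the energy identity over $\mathcal{O}\cap\{t\leq t_1\}$. Discard the nonnegative terms on $t=t_1$, and let $t_1\to\infty$. On the hyperboloid $\rho=1$ we obtain
\[\int_0^\infty\big((t+r)^2(\partial_+U)^2+(t-r)(\partial_-U)^2+W\big)\,d|y|\lesssim1.\]
There $(t\pm r)\partial_\pm U=U_\rho\pm\partial_{|y|}U$ and $0<t-r\leq1$, so $\cE(1)\lesssim1$. The energy inequality for \eqref{hyp} in backward cones then gives $\cE(\rho)\leq\cE(1)$.

For general data, these bounds follow by approximation and weak lower semicontinuity. Then $F(V)\in L^\infty_{\mathrm{loc}}L^2$, and the continuity of $V$ in the energy space follows from the linear theory.
\end{proof}

\end{document}
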